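\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Birth and death of Harvey--Lawson singularities]{Birth and death of Harvey--Lawson singularities in Lagrangian mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Lagrangian mean curvature flow in complex dimension three can create isolated conical singularities, as Joyce predicted. We construct a flow, starting from a smooth embedded exact Lagrangian with arbitrarily small Lagrangian angle, that becomes singular at one point and continues with exactly two Harvey--Lawson $T^2$-cone points. These later collide and cancel, and the flow is smooth from then on. More generally, circle invariant Lagrangians close to the product of a Lawlor neck and a line flow for all time, with only two kinds of singularity. For small perturbations of a thin neck, the conical points follow the nodal set of a solution of the linear heat equation.
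\end{abstract}

\maketitle

\section{Introduction}

This paper is about how isolated conical singularities come into existence along the Lagrangian mean curvature flow (LMCF). We have two reasons to study this question.

\begin{enumerate}
\item The programme of Thomas--Yau \cite{TY} and Joyce \cite{JoyceEMS} seeks to produce special Lagrangians by continuing the flow through its singularities, so one has to know which singular Lagrangians the flow can reach. In dimension three the basic isolated singularity is the Harvey--Lawson $T^2$-cone \cite{HL}. Joyce \cite[Section 3.6]{JoyceEMS} proposed that a smooth flow can become singular and then continue with two such conical points. This is a main reason for admitting singular Lagrangians into the programme.

\item Li--Sz\'ekelyhidi \cite{LS} showed that the $T^2$-cone is never a tangent flow at the first singular time of an exact flow. They remark that this leaves Joyce's proposal open. If conical points are created at all, they must emerge from a singularity of some other kind.
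\end{enumerate}

We show that Joyce's scenario does occur, together with its reverse, and we identify the singularity from which the cones emerge.

\subsection{Previous works}

Neves \cite{Neves1} proved that tangent flows of a graded LMCF are unions of special Lagrangian cones. The best understood case is the neck pinch, where the tangent flow is a transverse pair of planes. It is analysed in \cite{LSS, LS, CQZ}, and examples are given in \cite{Neves1, LO, Sz, StSu}. For surfaces, the flow can be restarted after a neck pinch as a smooth immersed flow \cite{LSS}, so no singular point persists. Behrndt \cite{Behrndt} proved short time existence for the flow of a Lagrangian that has stable conical singularities from the start. We know of no earlier flow in which such singularities develop from smooth initial data.

On the elliptic side, Joyce \cite{JoyceU1} studied circle invariant special Lagrangians in $\C^3$. He obtained singular solutions as limits of smooth ones on nonzero levels of the moment map, and found families in which two singular points merge. Those families are the model for his prediction, and we borrow his regularisation. Circle symmetry was used for the flow of surfaces by Lotay--Oliveira \cite{LO}.

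\subsection{Main results}

Let $U(1)$ act on $\C^3$ by $(e^{i\alpha}z_1,e^{-i\alpha}z_2,z_3)$. The words \emph{invariant} and \emph{equivariant} refer to this action, and its fixed set $\A=\{z_1=z_2=0\}$ is the \emph{axis}. We write
\[
R^2=|z_1|^2+|z_2|^2,\quad \mu=\tfrac12(|z_1|^2-|z_2|^2),\quad w=z_1z_2=v+iy,\quad z_3=x+iu .
\]
The following are invariant special Lagrangians with Lagrangian angle $\theta=0$:
\[
\Lambda_{a,c}=\{\mu=a,\ v=c,\ u=0\},\qquad C_\pm=\{|z_1|=|z_2|=|z_3|,\ \pm z_1z_2z_3\geq0\}.
\]
For $(a,c)\neq0$, $\Lambda_{a,c}$ is the product of a smooth two-dimensional Lawlor neck with a line, and it misses the axis. The cone $P=\Lambda_{0,0}$ consists of two planes $P_\pm=P\cap\{\pm y\ge0\}$, which meet along the line $\ell=\A\cap\{u=0\}$. The cones $C_\pm$, and their images under rotations of $z_3$, are the \emph{Harvey--Lawson cones}.

\begin{thm}\label{thm:life}
For every $\eta>0$ there is a Lagrangian Brakke flow $L_t$, $t\ge0$, in $\C^2\times(\C/2\pi\Z)$, and there are times $0<T_1<T_2<\infty$, with the following properties.
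\begin{itemize}
\item[(a)] $L_0\cong T^2\times\R$ is smooth, properly embedded and exact, and $|\theta|\le\eta$. The flow is smooth and embedded for $t<T_1$ and for $t>T_2$.
\item[(b)] At time $T_1$ the only singular point is the origin, and at time $T_2$ the only singular point is $(0,0,\pi)$. At both points the unique tangent flow is $P$.
\item[(c)] For $T_1<t<T_2$ there are exactly two singular points $(0,0,\pm\xi(t))$, where $\xi:(T_1,T_2)\to(0,\pi)$ is continuous, nondecreasing and onto. The unique tangent flow at $(0,0,\pm\xi(t))$ is $C_\pm$, and the dilations of $L_t$ about this point converge to $C_\pm$, smoothly away from the vertex.
\item[(d)] The flow is a limit of smooth Lagrangian mean curvature flows, defined for all $t\geq0$, whose initial data converge smoothly to $L_0$.
\end{itemize}
\end{thm}

The two cones are thus born at a point, travel around a circle in opposite directions, and annihilate each other. The flow comes from a general existence and structure theorem.

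\begin{thm}\label{thm:exist}
There is $\eta_0>0$ with the following property. Let $c>0$, and let $F$ be an equivariant symplectomorphism of $\C^3$ with $|DF-I|\le\eta_0$ and bounded higher derivatives.
\begin{itemize}
\item[(a)] For $0<a\le1$ the LMCF $L^a_t$ starting from $F(\Lambda_{a,c})$ is smooth for all $t\ge0$.
\item[(b)] Any sequence $a_i\to0$ has a subsequence along which $L^{a_i}_t$ converges, smoothly away from the axis, to a Brakke flow $L_t$ starting from the smooth exact Lagrangian $F(\Lambda_{0,c})$. We call $L_t$ a \emph{limit flow}.
\item[(c)] At each point where a limit flow meets the axis, either all tangent flows are Harvey--Lawson cones, or all are unions of two planes meeting along a line. We speak of \emph{Harvey--Lawson points} and \emph{two-plane points}.
\item[(d)] Near a Harvey--Lawson point, the singular set in spacetime is a continuous curve of Harvey--Lawson points, parametrized by time.
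\end{itemize}
\end{thm}

Harvey--Lawson points can therefore be created or destroyed only at two-plane points. The flow in Theorem \ref{thm:life} has extra reflection symmetries, but the creation of cones does not depend on them. Let $g$ be a smooth invariant function on $\C^3$, bounded together with all its derivatives. Let $G_\pm$ be the bounded solution of the heat equation on the plane $P_\pm$ with initial value $g$, and define
\[
\mathcal D(x,t)=(G_--G_+)\big((0,0,x),t\big).
\]

\begin{thm}\label{thm:nodal}
Let $K\subset\R\times(0,\infty)$ be compact. There is $\epsilon_0>0$ such that the statements below hold whenever $0<\epsilon\le\epsilon_0$ and $0<c\le\epsilon^2$, the map $F$ is the time $\epsilon$ flow of $JDg'$ for a function $g'$ of the same kind as $g$ with $\|g'-g\|_{C^3}\le\epsilon_0$, and $L_t$ is any limit flow starting from $F(\Lambda_{0,c})$.
\begin{itemize}
\item[(a)] If $\mathcal D\ne0$ on $K$, then there is no singular point with $(x,t)\in K$.
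\item[(b)] Suppose that $K=[x_1,x_2]\times[t_1,t_2]$, that $\partial_x\mathcal D\neq0$ on $K$, and that $\mathcal D(x_1,t)\mathcal D(x_2,t)<0$ for $t\in[t_1,t_2]$. Then at every time in $[t_1,t_2]$ there is a singular point with $x\in[x_1,x_2]$, and all such points are Harvey--Lawson points.
\end{itemize}
\end{thm}

For example, take $g=y\chi(R)h(x)$ with a cutoff function $\chi\geq0$ equal to $1$ near $0$. Then $\mathcal D=-d(t)\,e^{t\partial_x^2}h$ with $d(t)>0$. So the cones can be made to follow the simple zeros of any such solution of the one-dimensional heat equation, and arbitrarily many of them can be created.

\begin{remark}
Circle invariance is assumed throughout, and the stability in Theorem \ref{thm:nodal} is stability among invariant initial data. We do not claim that the limit flow is independent of the sequence $a_i$. The theorems hold for every limit flow.
\end{remark}

\subsection{Outline of the proofs}

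On the level $\mu=a>0$ the circle acts freely, so the flow $L^a_t$ has no fixed points. By White's regularity theorem, no limit of such flows can cross the axis as a single smooth sheet. We combine this with a classification of invariant cones of low density to show that points of density close to two lie close to the axis. Away from the axis, blow-up limits split off a line and so have integer density. Together these facts give a bound $|A|\le C/R$ that is uniform in $a$.

The main difficulty is to show that Harvey--Lawson points really occur, since a priori the neck could collapse along a whole curve of two-plane points. We use the fact that the two planes meet in codimension two. A line has zero capacity in $\R^3$, so near a two-plane point a solution of the heat equation that takes different values on the two sheets can lose this difference only more slowly than $r^{1/2}$ as the scale $r$ shrinks. The coordinate $u$ solves the heat equation, and it oscillates by at most $2r$ at scale $r$. Hence there are no two-plane points where the sheets lie at different heights $u$. The same principle, applied to $\theta$, stops a two-plane point from lingering. Applied to the Lagrangian potential, it decides on which side of the axis the neck passes. The iteration over scales is a simple form of the three annulus arguments of \cite{LSS, LS}, and the use of the potential goes back to \cite{Neves1}.

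\subsection{Organisation}

Section \ref{sec:prelim} contains background and the classification of cones. Section \ref{sec:away} proves the curvature estimate and constructs limit flows. Section \ref{sec:heat} studies the heat equation near a pair of planes, and Section \ref{sec:sym} treats the flow with reflection symmetries. The main theorems are proved in Section \ref{sec:main}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Invariant Lagrangians}

The action is generated by $X=(iz_1,-iz_2,0)$, and $|X|=R$. On a connected invariant Lagrangian $L$ the moment map $\mu$ is a constant $a$, and $R^2=2\sqrt{|w|^2+a^2}$. Away from the axis, the quotient of $\{\mu=a\}$ has coordinates $(w,z_3)$ and K\"ahler metric $R^{-2}|dw|^2+|dz_3|^2$. We write $\omega_a$ for its K\"ahler form, and $\Sigma=L/U(1)$ for the quotient Lagrangian surface. For $\Omega=dz_1\wedge dz_2\wedge dz_3$ we have $\iota_X\Omega=i\,dw\wedge dz_3$, so $\theta$ is the phase of this form on $\Sigma$. In particular
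\begin{equation}\label{eq:angle}
\theta=-\arctan V'(y)\quad\text{on }\{v=V(y),\ u=0\}.
\end{equation}
Each $\Lambda_{a,c}$ is minimal with density two at infinity, so it has entropy two.

\subsection{Invariant cones}

For $\varphi\in\R/2\pi\Z$ consider the special Lagrangian plane
\[
P^\varphi=\{\mu=0,\ w\in ie^{i\varphi}[0,\infty),\ z_3\in e^{-i\varphi}\R\}.
\]
Thus $P_+=P^0$ and $P_-=P^\pi$. Let $\cP$ be the compact family of pairs $P^\varphi\cup P^{\varphi+\pi}$. Invariant cones were studied by Haskins \cite{Haskins}. We need only the following statement, and include a proof.

\begin{lemma}\label{lem:cones}
Let $C\subset\{\mu=0\}$ be a nonzero invariant conical integral current, which is special Lagrangian with $\theta=0$ and has no boundary outside $\A$. If its density is less than $9/4$, then $C$ is a sum of one or two planes $P^\varphi$, or $C=C_\pm$. The density of $C_\pm$ is $\pi/\sqrt3$.
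\end{lemma}

\begin{proof}
At $z\in\{\mu=0\}\setminus\A$ the vectors $z$ and $X$ are Hermitian orthogonal, so they lie in a unique special Lagrangian plane with $\theta=0$. Its third direction is $-i(\bar z_2\bar z_3,\bar z_1\bar z_3,-2\bar z_1\bar z_2)$. The quotient of the link of $C$ is therefore tangent to the nowhere vanishing vector field
\[
w'=-2i|w|\bar z_3,\qquad z_3'=2i\bar w\qquad\text{on }\{2|w|+|z_3|^2=1,\ w\ne0\}.
\]
By the constancy theorem in flow boxes, it is a sum of complete orbits with positive integer multiplicities. Along an orbit $I=\re(wz_3)$ is constant. With $q=|z_3|^2$ we have
\[
q'^2=4\big(q(1-q)^2-4I^2\big),\qquad z_3''+2(1-q)z_3=0,\qquad \im(\bar z_3z_3')=2I .
\]
Both $X$ and the vector field have length $\sqrt{1-q}$, so an orbit contributes $\frac12\int(1-q)$ to the density. The orbits with $I=0$ give the planes $P^\varphi$. Those with $I^2=1/27$ have $q=1/3$ and give $C_\pm$, of density $\pi/\sqrt3$.

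Suppose that $0<I^2<1/27$. The cubic $q(1-q)^2-4I^2$ has roots $0<e_1<\frac13<e_2<1<e_3$ with sum $2$, and $q$ oscillates periodically between $e_1$ and $e_2$. The orbit stays in a compact set and has finite length, so it is closed. The argument of $z_3$ is monotone; let $\Phi$ be the absolute value of its change over one period of $q$. The functions $f=\pm\sqrt{q-e_1}$ and $h=q-\frac13$ satisfy
\[
f''+\big(2(1-q)-e_1\big)f=0,\qquad h''+6(1-q)h=0 .
\]
In each period $f$ has one zero and $h$ has two. Sturm comparison with the real solutions $\im(e^{i\alpha}z_3)$ gives $\pi<\Phi<2\pi$. So a closed orbit contains at least three periods. Each period contributes
\[
\frac12\int_{e_1}^{e_2}\frac{(1-q)\,dq}{\sqrt{(q-e_1)(e_2-q)(e_3-q)}}\ \ge\ \frac{\pi}{2\sqrt{e_3}}\Big(1-\frac{e_1+e_2}2\Big)=\frac{\pi\sqrt{e_3}}4>\frac\pi4
\]
to the density. Since $3\pi/4>9/4$, this case does not occur.
\end{proof}

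\subsection{Preliminaries for the flow}

A properly immersed Lagrangian with bounded geometry has a unique mean curvature flow with bounded curvature, which continues as long as the curvature stays bounded \cite{CY}. The flow keeps the symmetries of the initial data and remains Lagrangian \cite{Smoczyk}, with $H=J\nabla\theta$. We use the normal parametrization, write $\Box=\partial_t-\Delta$, and call $f$ \emph{caloric} if $\Box f=0$. The functions $\theta$ and $z_j$ are caloric, and $\Box|z_j|^2=-2$. Hence
\begin{equation}\label{eq:evol}
\Box\mu=0,\qquad \Box R^2=-4,\qquad \Box R\le-1/R,\qquad \Box\log R\le0 .
\end{equation}
Let $\lambda_z=\langle Jz,\cdot\rangle$ be the Liouville form. Local primitives $\beta$ of $\lambda$ along the flow can be chosen so that $\beta+2t\theta$ is caloric \cite[Section 6]{Neves1}.

\begin{lemma}\label{lem:linear}
Let $f$ be a real linear combination of $v$ and $y$. Along an invariant LMCF away from the axis, $\Box f=\langle b,\nabla f\rangle-kf$, where $|b|\le C/R$ and $0\le k\le2/R^2$.
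\end{lemma}

\begin{proof}
On horizontal vectors $(dz_1,dz_2)=R^{-2}(\bar z_2,\bar z_1)\,dw$. Adding the contribution of the orbit direction gives
\[
\Box w=-2\nabla z_1\cdot\nabla z_2=-2R^{-2}w-2R^{-4}\bar w\,\nabla w\cdot\nabla w,
\]
where the dot is complex bilinear. We may assume $f+if^*=e^{i\alpha}w$. The claim then holds with $b=-2R^{-4}(f\nabla f+2f^*\nabla f^*)$ and $k=2R^{-4}(R^2-|\nabla f^*|^2)$, because $|\nabla f|,|\nabla f^*|\le R$.
\end{proof}

Let $\rho_{z,t}$ be the backwards heat kernel centred at $(z,t)$, and put $\Theta(z,t,r)=\int_{L_{t-r^2}}\rho_{z,t}$. We use three known results, for smooth flows with bounded area ratios and bounded angle.

\begin{itemize}
\item[(F1)] (Huisken \cite{Huisken}.) The ratio $\Theta(z,t,r)$ is nondecreasing in $r$. A subsolution $f\ge0$ of polynomial growth satisfies $f(z,t)\le\int_{L_0}f\rho_{z,t}$. Moreover $\frac d{ds}\int_{L_s}\theta^2\rho_{z,t}\le-2\int_{L_s}|H|^2\rho_{z,t}$.
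\item[(F2)] (White \cite{White}.) There is $\epsilon_*>0$ such that if $\Theta\le1+\epsilon_*$ at all points and scales in a parabolic ball, then the curvature and its derivatives satisfy scale invariant bounds in a smaller ball. In particular, convergence of smooth flows to a multiplicity one plane is smooth.
\item[(F3)] (Neves \cite[Section 5]{Neves1}, in the form given in \cite[Section 2.4]{LS}.) Suppose a sequence of flows on $[s_0,s_1)$ has uniformly bounded area ratios and $\sup|\theta|\to0$. Then a subsequence converges as measures, for every $s\in[s_0,s_1)$, to one special Lagrangian integral current with $\theta=0$.
\end{itemize}

\begin{lemma}\label{lem:nofix}
Smooth invariant flows on nonzero levels of $\mu$ cannot converge, in a spacetime neighbourhood of a point of the axis, to a static multiplicity one plane through that point.
\end{lemma}

\begin{proof}
By (F2) they would be invariant graphs over the plane near that point. The point of the graph lying over a fixed point is fixed, and there $\mu=0$.
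\end{proof}

\section{Estimates away from the axis}\label{sec:away}

We call $F$ \emph{$\eta$-admissible} if it is an equivariant symplectomorphism with $|DF-I|\le\eta$ and bounded higher derivatives. Such a map preserves $\A$ and $\mu$. The Lagrangians $F(\Lambda_{a,c})$, $0\le a\le1$, have uniformly bounded geometry, $|\theta|\le C\eta$, and entropy at most $2+C\eta$. The last two bounds and the equation $\mu=a$ persist along the flow $L^a_t$. Let $\sigma(z)=\bar z$.

\begin{definition}
A flow is \emph{$\kappa$-close} to $\Pi\in\cP$ at $(z,t)$ and scale $r$ if the following holds in $B_2$ for all $s\in[-4+\kappa,0]$. The set $r^{-1}(L_{t+r^2s}-z)$ lies within distance $\kappa$ of $\Pi$. Outside the $\kappa$-neighbourhood of the singular line of $\Pi$, it is a graph over $\Pi$ with $C^2$ norm at most $\kappa$. We call the parts lying over the two planes the \emph{sheets}.
\end{definition}

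\subsection{Points of density close to two}

\begin{prop}\label{prop:two}
For each $\kappa>0$ there is $\eta>0$ with the following property. Suppose that $F$ is $\eta$-admissible, that $a>0$, that $L^a$ is smooth on $[0,t]$, and that $\Theta(z,t,r)\ge2-\eta$ for some $r\le\sqrt t/2$. Then $R(z)\le\kappa r$, and at every scale in $[r,\sqrt t/2]$ the flow is $\kappa$-close at $(z,t)$ to an element of $\cP$. If $F$ commutes with $\sigma$, this element can be taken to be $P$.
\end{prop}

\begin{proof}
Consider a sequence of such flows and points $(z^i,t_i)$, with scales $r_i$ and with $\eta_i\to0$. Put $R_i=R(z^i)$. Rescale about $(z^i,t_i)$ by any $\varrho_i\in[r_i,\sqrt{t_i}]$. By (F3) a subsequence converges to a static special Lagrangian $C$. It has entropy at most $2$, and by (F1) its Gaussian area at the origin at scale one equals $2$. So $C$ is a cone of density $2$.

If $\varrho_i=\sqrt{t_i}$, then $C$ is also the limit of the rescaled initial data. The rescaled maps $F_i$ converge to translations, with derivatives tending to the identity. So $C$ is a limit of translates of the $\Lambda_{a,c}$, and such a limit is a translate of some $\Lambda_{a,c}$, a single plane, or empty. Hence $C=P$, and $R_i/\sqrt{t_i}\to0$.

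Now let $\varrho_i\in[\max(r_i,R_i),\sqrt{t_i}]$. If $R_i/\varrho_i\to0$, then $C$ is invariant and lies in $\{\mu=0\}$. By Lemma \ref{lem:cones} it is a sum of two planes, and by Lemma \ref{lem:nofix} they meet the axis in the same line. So $C\in\cP$, or $C$ is a plane of multiplicity two. If $R_i/\varrho_i$ has a positive limit, then $C$ is a cone about each point of a circle. It is then invariant under a two-dimensional space of translations, and so it is a plane of multiplicity two.

The planes of multiplicity two form a compact set disjoint from $\cP$, and the rescaled slices depend continuously on the scale. Since the limit at scale $\sqrt{t_i}$ lies in $\cP$, so do all the limits in this range. Taking $\varrho_i=\max(r_i,R_i)$ shows that $R_i/r_i\to0$, so the range is all of $[r_i,\sqrt{t_i}]$. Closeness now follows from (F1) and (F2).

Finally suppose that $F_i$ commutes with $\sigma$, and put $u_i=|u(z^i)|$. The scale $\sqrt{t_i}$ shows that $u_i/\sqrt{t_i}\to0$. Let $\varrho_i\ge\max(r_i,u_i)$. If $u_i/\varrho_i\to0$, then $C$ is $\sigma$-invariant, so it is $P$ or $P'=P^{\pi/2}\cup P^{-\pi/2}$. Otherwise $C$ has a second vertex, displaced in the $u$-direction, and $C=P'$. By continuity in the scale, the limit is always $P$. As before, this forces $u_i/r_i\to0$.
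\end{proof}

\subsection{The curvature estimate}

\begin{prop}\label{prop:curv}
There are $\eta,c_1>0$ such that if $F$ is $\eta$-admissible and $a>0$, then $L^a_t$ is smooth and embedded for all $t\geq0$, and
\begin{equation}\label{eq:curv}
\Theta(z,t,r)\le1+\epsilon_*\ \text{ for }r\le c_1\min(R,\sqrt t),\qquad |\nabla^kA|\le\frac{C_k}{\min(R,\sqrt t)^{k+1}} .
\end{equation}
\end{prop}

\begin{proof}
We prove the first bound on the maximal interval of existence. If it fails, there is a sequence with $\eta_i\to0$, $\Theta(z^i,t_i,r_i)>1+\epsilon_*$ and $r_i/\min(R_i,\sqrt{t_i})\to0$. Rescale by $r_i$. By (F3) the limit is a static special Lagrangian, and it is invariant under a translation, which is the limit of the circle action. Its tangent cone at infinity is the product of a line with a special Lagrangian cone in $\C^2$, so it has integer density. This density exceeds $1$, and therefore equals $2$. Hence there are scales $r_i'$ with $r_i'/\min(R_i,\sqrt{t_i})\to0$ and $\Theta(z^i,t_i,r_i')\to2$. This contradicts the bound $R(z)\le\kappa r$ in Proposition \ref{prop:two}.

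The first bound gives embeddedness, and by (F2) it gives the second. Since $R^2\ge2a$, the curvature stays bounded and the flow exists for all time.
\end{proof}

\subsection{Limit flows}

For a short time the flows $L^a_t$, $0\le a\le1$, have uniformly bounded geometry. Together with \eqref{eq:curv}, this lets us take a limit along a subsequence of any $a_i\to0$. The convergence is smooth, with multiplicity one, away from $\A$. The area ratio bound prevents mass from concentrating on $\A$, so the measures converge at every time. The limit flow $L_t$ is an integral Brakke flow satisfying \eqref{eq:curv} and the conclusions of Proposition \ref{prop:two}. It agrees with the classical flow as long as it stays a positive distance from the axis.

Let $S$ be the set of points $(z,t)$ with $z\in\A$ at which the limit flow has positive Gaussian density. By (F1), $S$ is closed and the density on it is at least $1$. It consists of the points of $\A\times(0,\infty)$ that are limits of points of the flows $L^{a_i}$.

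\begin{lemma}\label{lem:selfsim}
Let $\eta$ be small. Consider a limit of parabolic rescalings of a limit flow, about points of the axis at times tending to some $t_0>0$, with scales tending to zero. If it is nonempty and self-similar, then it is a static Harvey--Lawson cone, or a static union of two distinct planes meeting along a line in $\A$.
\end{lemma}

\begin{proof}
By a diagonal argument this flow is a limit of smooth invariant flows on nonzero levels of $\mu$. By \eqref{eq:curv} it is smooth, with multiplicity one, away from the axis. The last inequality in (F1) passes to the limit. As $\theta$ is a function of the tangent plane, $\int\theta^2\rho$ is constant along a self-similar flow, and so $H=0$. Each component of the regular part is then a special Lagrangian cone, and Lemma \ref{lem:cones} applies to it after a rotation of $z_3$. The total density is at most $2+C\eta$, so we have one Harvey--Lawson cone or at most two planes. Lemma \ref{lem:nofix} excludes a single plane, and also two planes that meet $\A$ in different lines.
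\end{proof}

So each point of $S$ is a Harvey--Lawson point, of density $\pi/\sqrt3<2$, or a two-plane point, of density $2$. In particular $S$ is exactly the singular set. At a two-plane point $(z,t)$, Proposition \ref{prop:two} applies at all scales $r\le\sqrt t/2$.

\section{The heat equation near a pair of planes}\label{sec:heat}

Fix a centre $(z^0,t_0)$ with $z^0=(0,0,x_0+iu_0)$. For a limit flow, let $Q_r$ be the set of regular points with $|z-z^0|\le r$ and $t_0-r^2\le t\le t_0$. When the flow is close to a pair of planes at scale $r$, we define the \emph{jump} of a function $f$ by
\[
\mathcal J(r)=\inf\big(f(p_+)-f(p_-)\big).
\]
Here $p_+$ and $p_-$ range over the points of the first and second sheet with $t=t_0$, $R=r/2$ and $|z_3-z_3^0|\le r/4$. The sheets are labelled consistently from one scale to the next. When the pair is $P$, the first sheet is the one on which $y>0$, and we call it the upper sheet.

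\subsection{Crossing the neck}

\begin{lemma}\label{lem:arc}
Suppose that $a>0$ and that $L^a$ is $\kappa$-close to $P$ at $(z^0,t_0)$ and scale $r$, with $\kappa$ small. Then there is an arc in $\Sigma^a_{t_0}\cap\{R\le r/2,\ |z_3-z_3^0|\le r/4\}$ that joins the two sheets at $R=r/2$, on which $x$ is constant, and which satisfies $\int R\,ds\le Cr^2$.
\end{lemma}

\begin{proof}
The circle acts freely, so $\Sigma^a_{t_0}$ is a smooth surface. For almost every $x'$ with $|x'-x_0|\le r/8$, its slice by $\{x=x',\ R\le r/2,\ |u-u_0|\le r/8\}$ is a compact one-manifold. By closeness it has exactly two boundary points, one on each sheet, so these are joined by an arc. The volume element of $L^a$ is $2\pi R$ times the area element of $\Sigma^a$. The coarea formula and the area ratio bound give a slice with $\int R\,ds\le Cr^2$.
\end{proof}

\subsection{Persistence of jumps}

\begin{lemma}\label{lem:conv}
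Suppose that limit flows $L^i$ are $\kappa_i$-close to $\Pi\in\cP$ at scale $1$ about a common centre, where $\kappa_i\to0$. Let $f_i$ be caloric on $Q_1$ with $|f_i|\le1$. Then a subsequence converges, locally smoothly away from the axis, to functions $f_\pm$ that are smooth and caloric on the two planes, including across their common line. For $r<1$,
\[
\limsup_{i\to\infty}\ \sup_{Q_r}f_i\le\max_\pm\ \sup_{Q_r}f_\pm ,
\]
and the corresponding statement holds for infima.
\end{lemma}

\begin{proof}
Convergence follows from interior estimates, and a line in $\R^3$ is removable for bounded caloric functions. It remains to bound $f_i$ at a point $(z',t')\in Q_r$ with $R(z')<\gamma$, where $\gamma$ is small. For small $s$, consider the part of the flow in
\[
\{R\le\gamma,\quad t\le t',\quad |z_3-z_3'|^2+t'-t\le s^2\}.
\]
Let $m\geq-1$ be an upper bound for $f_i$ on its boundary portion $R=\gamma$. The function
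\[
b=s^{-2}\big(|z_3-z_3'|^2+t'-t+\gamma^2-R^2\big)
\]
is nonnegative there, is at least $1$ on the rest of the boundary, and satisfies $\Box b=s^{-2}>0$. By \eqref{eq:evol}, $\log(\gamma/R)$ is a supersolution that tends to infinity at the axis. The maximum principle gives $f_i\le m+2b+\delta\log(\gamma/R)$ for every $\delta>0$. Hence $f_i(z',t')\le m+2\gamma^2/s^2$. Now let $i\to\infty$, then $\gamma\to0$, and then $s\to0$.
\end{proof}

\begin{lemma}\label{lem:jump}
For every sufficiently small $\varrho\in(0,\frac14]$ there is $\kappa>0$ with the following property. Suppose that a limit flow is $\kappa$-close to elements of $\cP$ at all scales in $(r',r]$. Let $f$ be bounded and caloric on $Q_r$, with $\osc_{Q_r}f\le2\mathcal J(\varrho r)$. Then
\[
\mathcal J(\varrho^kr)\ge\varrho^{(k-1)/2}\mathcal J(\varrho r)\qquad\text{for all $k\ge1$ with }\varrho^kr>r' .
\]
\end{lemma}

\begin{proof}
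By induction it suffices to show that $\osc_{Q_r}f\le2\mathcal J(\varrho r)$ implies
\[
\osc_{Q_{\varrho r}}f\le2\mathcal J(\varrho^2r)\qquad\text{and}\qquad\mathcal J(\varrho^2r)\ge\tfrac12\mathcal J(\varrho r).
\]
Suppose this fails along a sequence with $\kappa\to0$. Normalize so that $r=1$, $\inf_{Q_1}f=0$ and $\sup_{Q_1}f=1$, and apply Lemma \ref{lem:conv}. On $Q_\varrho$ the limits $f_\pm$ differ from their values $c_\pm$ at the centre by at most $C_0\varrho$, where $C_0$ is universal. Take $C_0\varrho\le1/100$. In the limit, $\mathcal J(\varrho)$, $\mathcal J(\varrho^2)$ and $\osc_{Q_\varrho}f$ are all within $1/50$ of $c_+-c_-$, while $\mathcal J(\varrho)\ge1/2$. So both inequalities hold for large $i$, a contradiction.
\end{proof}

\subsection{Positive solutions}

When the flow is close to $P$ at scale $r$, put
\[
A_r=\{t=t_0-r^2/4,\ \ y>0,\ \ r/4\le R\le r/2,\ \ |z_3-z_3^0|\le r/4\}.
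\]

\begin{lemma}\label{lem:pos}
For every sufficiently small $\varrho$ there is $\kappa>0$ with the following property. If a limit flow is $\kappa$-close to $P$ at scale $r$, and $f\ge0$ is caloric on $Q_r\cap\{y>0\}$, then $\inf_{A_{\varrho r}}f\ge\varrho^{1/2}\inf_{A_r}f$.
\end{lemma}

\begin{proof}
Take $r=1$, and take the centre to be $(0,0)$. On $P_+\cap B_1$ solve the heat equation with zero boundary values, starting at time $-1/4$ from a nonzero smooth function $0\le\phi_0\le1$ supported in the interior of $A_1$. The solution is at least some universal $3c_0>0$ on $B_{1/2}\times[-1/16,0]$. Let $\varrho\le\min(c_0^2,\frac14)$. A line has zero capacity in $\R^3$. So for small $\gamma$ the corresponding solution on $P_+\cap B_1\cap\{R>\gamma\}$, with zero boundary values, is at least $2c_0$ near $A_\varrho$. For small $\kappa$, the corresponding solution on the upper sheet is at least $c_0$ on $A_\varrho$. The claim follows from the maximum principle.
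\end{proof}

From now on $\varrho$ is fixed so that Lemmas \ref{lem:jump} and \ref{lem:pos} hold. We then take $\kappa$ small, and finally $\eta$ small as in Proposition \ref{prop:two}.

\section{A flow with reflection symmetries}\label{sec:sym}

\subsection{Initial data and sign conditions}

Let $\delta>0$ be small, and put $\delta'=\sinh2\delta$. The time $\delta$ flow of $JDy$ is a linear equivariant map. It fixes $y$ and $z_3$ and solves $v'=-R^2$, so it takes $\Lambda_{a,1}$ to
\[
\big\{\mu=a,\ \ v=\cosh2\delta-\delta'\sqrt{1+a^2+y^2},\ \ u=0\big\}.
\]
By \eqref{eq:angle}, here $\tan\theta=\delta'y/\sqrt{1+a^2+y^2}$. Let $\chi\not\equiv0$ be a smooth odd function, supported in $1\le|y|\le2$ and nonnegative for $y>0$. Let $\psi$ be a cutoff function equal to $1$ on $[0,10]$. Define $F$ to be the linear map above, followed by the time $\epsilon$ flow of $JD\big(\cos x\,\chi(y)\psi(R)\big)$, where $0<\epsilon\ll\delta$. For small $\delta$ this map is $\eta$-admissible.

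The quotient of $L^a_0=F(\Lambda_{a,1})$ is a graph over the $(x,y)$-plane. On it
\begin{equation}\label{eq:init}
y\theta\ge0,\qquad u=-\epsilon\sin x\,\chi(y),\qquad |v+\delta'|y||\le2 .
\end{equation}
The map $F$ commutes with $\sigma$, with $\tau(z)=(z_1,z_2,-z_3)$, and with translation of $x$ by $2\pi$. The flows $L^a_t$ and their limit flows share these symmetries.

\begin{lemma}\label{lem:signs}
Let $a>0$ and $t>0$. On $L^a_t$, the function $\theta$ has the same sign as $y$, and $u$ has the same sign as $-y\sin x$. The set $\Gamma^a_t=\Sigma^a_t\cap\{y=0\}$ is a graph $\{v=V^a(x,t),\ u=0\}$ over the $x$-axis. The function $V^a$ is even and $2\pi$-periodic in $x$, increasing in $x$ on $[0,\pi]$, and decreasing in $t$. The same holds for $a=0$ and small $t$.
\end{lemma}

\begin{proof}
Parametrize $\Sigma^a_t$ by the initial values $(p,q)$ of $(x,y)$. By symmetry, $y=u=\theta=0$ on $\{q=0\}$, while $z_3=0$ on $\{p=0\}$ and $z_3=\pi$ on $\{p=\pi\}$. On finite time intervals the flow has bounded geometry, and all the functions involved grow polynomially. The strong maximum principle, with Lemma \ref{lem:linear} and \eqref{eq:init}, gives
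\[
y,\theta>0\ \text{ for }q>0,\qquad 0<x<\pi\ \text{ for }0<p<\pi,
\]
and $u<0$ where both conditions hold. This proves the sign statements, and shows that $\Gamma^a_t=\{q=0\}$.

The curve $\Gamma^a_t$ lies in the $(v,x)$-plane. Write its unit tangent, in the direction of increasing $p$, as $n_ve_v+n_xe_x$, where $e_v,e_y,e_x,e_u$ are the unit coordinate vectors of the quotient. Since $\Sigma^a_t$ is Lagrangian and $\sigma$-invariant, the conormal pointing into $\{q>0\}$ is $\nu=n_xe_y-n_ve_u$. Hopf's lemma gives $\partial_\nu y>0$ and $\partial_\nu\theta>0$, and also $\partial_\nu u<0$ for $0<p<\pi$. The first inequality says that $n_x>0$, so $\Gamma^a_t$ is a graph. The third says that $n_v>0$, so $\partial_xV^a>0$ on $(0,\pi)$. Finally $H=(\partial_\nu\theta)J\nu=-(\partial_\nu\theta)(n_xe_v-n_ve_x)$, so $\partial_tV^a<0$.
\end{proof}

Let $\gamma^a_t=\Sigma^a_t\cap\{x=0,\ y\ge0\}$. By symmetry $u=0$ on it. It is a properly embedded arc in the upper half of the $w$-plane, running from $\Gamma^a_t$ to infinity. The next lemma is a localized form of the usual formula for the area swept out by an equivariant flow; compare \cite{Neves1, LO}.

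\begin{lemma}\label{lem:area}
Suppose that for $t\in[t_1,t_2]$ the curve $\gamma^a_t$ meets $\{r\le R\le2r\}$ in a single arc crossing this annulus, along which $R$ is increasing and $\theta\ge\vartheta$. Then $\vartheta(t_2-t_1)\le Cr^2$.
\end{lemma}

\begin{proof}
Let $\zeta$ be a nonincreasing function of $R$, equal to $1$ for $R\le r$ and to $0$ for $R\ge2r$. Let $E_t$ be the part of the upper half plane to the right of $\gamma^a_t$. By symmetry the curve moves within the $w$-plane, with velocity $J\nabla\theta$, and $\theta=0$ at its endpoint. Hence
\[
\frac d{dt}\int_{E_t}\zeta\,\omega_a=\int_{\gamma^a_t}\zeta\,d\theta=-\int_{\gamma^a_t}\theta\,d\zeta\ \ge\ \vartheta .
\]
On the other hand $0\le\int_{E_t}\zeta\,\omega_a\le Cr^2$.
\end{proof}

\subsection{The singular set}

Fix a limit flow, obtained along a sequence $a_i\to0$. By Proposition \ref{prop:two}, at a two-plane point $(z^0,t_0)$ it is $\kappa$-close to $P$ at every scale up to $\sqrt{t_0}/2$.

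\begin{lemma}\label{lem:zeros}
We have $S\subset\ell\times(0,\infty)$, so we may regard $S$ as a set of pairs $(x,t)$. If $(x,t)\in S$, then $V^{a_i}(x_i,t)\to0$ for some $x_i\to x$. If $(x,t)\notin S$, then $|V^{a_i}|$ has a uniform positive lower bound near $(x,t)$ for large $i$.
\end{lemma}

\begin{proof}
The last statement holds because $R^2=2\sqrt{(V^a)^2+a^2}$ on $\Gamma^a_t$. Let $(z^0,t_0)\in S$, and let $r$ be small. For large $i$, there is a path in $L^{a_i}_{t_0}\cap B_{2r}(z^0)$ along which $y$ changes sign. At a Harvey--Lawson point this holds because $y$ changes sign on the connected link of the cone. At a two-plane point it follows from Lemma \ref{lem:arc}. So $\Gamma^{a_i}_{t_0}$ meets $B_{2r}(z^0)$, which proves the other statements.
\end{proof}

After passing to a subsequence, the complement of $S$ in $\R\times[0,\infty)$ splits into two open sets $U_+$ and $U_-$, according to the eventual sign of $V^{a_i}$. The initial time lies in $U_+$. Lemmas \ref{lem:signs} and \ref{lem:zeros} show that if $0\le x\le x'\le\pi$ and $t\ge t'$, then
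\begin{equation}\label{eq:mono}
(x,t)\in U_+\Rightarrow(x',t')\in U_+,\qquad (x',t')\in U_-\Rightarrow(x,t)\in U_- .
\end{equation}

\begin{lemma}\label{lem:strict}
Let $(x_0,t_0)$ be a two-plane point, and let $r$ be small. Then $\theta>0$ on $A_r$. If $0<x_0<\pi$, then also $u<0$ on $A_r$.
\end{lemma}

\begin{proof}
Let $f=\theta$ on the region $\{y>0\}$, or $f=-u$ on the region $\{y>0,\ 0<x<\pi\}$. In both cases $f\ge0$ is caloric. Suppose that $f$ vanishes at a point of $A_r$. The strong maximum principle propagates this zero backwards in time, through the upper sheets at successively larger scales, up to the scale $r_1=\sqrt{t_0}/2$. So $f$ vanishes at a point of the upper sheet with $R=r_1$, at time $2\kappa r_1^2$.

Follow this point back to time zero. By \eqref{eq:curv} it moves a distance at most $C\sqrt\kappa\,r_1$, so it stays in $\{y>0\}$. By symmetry it does not cross $\{x\in\pi\Z\}$. Hence $f$ vanishes along this trajectory for all small $t>0$. This contradicts Lemma \ref{lem:signs} for $a=0$.
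\end{proof}

\begin{prop}\label{prop:types}
Let $(x_0,t_0)\in S$.
\begin{itemize}
\item[(a)] If $0<x_0<\pi$, then the unique tangent flow is $C_+$.
\item[(b)] If $x_0\in\{0,\pi\}$, then the unique tangent flow is $P$.
\item[(c)] The set $S$ contains no segment $\{x_0\}\times[t_1,t_2]$ with $x_0\in\{0,\pi\}$ and $t_1<t_2$, and no segment $[x_1,x_2]\times\{t_0\}$ with $x_1<x_2$.
\end{itemize}
\end{prop}

\begin{proof}
(a) Suppose that this is a two-plane point. By Lemmas \ref{lem:strict} and \ref{lem:pos}, $\inf_{A_r}(-u)\ge c\,r^{1/2}$ along a sequence $r\to0$, for some $c>0$. But $u=0$ at the centre, so $|u|\le r$ on $A_r$. This is a contradiction, and so every tangent flow is a Harvey--Lawson cone. It is $\sigma$-invariant and has small angle, so it is $C_+$ or $C_-$. On $C_-$ the functions $u$ and $y$ have the same sign, which Lemma \ref{lem:signs} excludes.

(b) We treat $x_0=0$, the other case being the same. Every tangent flow is $\tau$-invariant, and no Harvey--Lawson cone is. So a tangent flow is a $\sigma$-invariant pair of planes close to $P$, with angle $\vartheta\ge0$ on the upper plane and $-\vartheta$ on the lower plane. For any $M>1$, apply Lemma \ref{lem:area} on $[t_0-Mr^2,t_0-r^2]$, along the scales $r\to0$ that define the tangent flow. This gives $(M-1)\vartheta\le C$, so $\vartheta=0$. The only $\sigma$-invariant element of $\cP$ close to $P$ is $P$ itself.

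(c) Suppose that $\{0\}\times[t_1,t_2]\subset S$. All these points are two-plane points. For a fixed small scale, Lemma \ref{lem:strict} and compactness give a positive lower bound for $\theta$ on the corresponding sets $A_r$, uniformly for $t_0\in[t_1,t_2]$. By Lemma \ref{lem:pos}, $\inf_{A_r}\theta\ge c\,r^{1/2}$ along a sequence $r\to0$, again uniformly in $t_0$. Apply Lemma \ref{lem:area} to $L^{a_i}$ for large $i$, on the annulus $\{r/4\le R\le r/2\}$. We obtain $c\,r^{1/2}(t_2-t_1)\le Cr^2$, and so $t_1=t_2$. The case $x_0=\pi$ is the same.

A horizontal segment in $S$ would contain a Harvey--Lawson point in its interior, by (a) and symmetry. By upper semicontinuity of density, the tangent flow there would contain $\ell$. But $C_\pm$ meets the axis only at its vertex.
\end{proof}

\begin{prop}\label{prop:flip}
The set $S$ meets the line $x=\pi$.
\end{prop}

\begin{proof}
Suppose not, so that $(\pi,t)\in U_+$ for all $t$. Fix $t_1$, and take $i$ so large that $V^{a_i}(\pi,t)>0$ on $[0,t_1]$. We drop the index $i$. Constants below do not depend on $t_1$ or $i$.

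We claim that $V^a\ge-M$ on $[0,t_1]$ for some constant $M$. For bounded $t$ this holds because points with $R\ge1$ move with bounded speed. Suppose that $t$ is large and that $V^a(0,t)$ is very negative, and let $z$ be a corresponding point of $L^a_t$. By \eqref{eq:curv}, in a ball about $z$ of radius much larger than $2\pi$, the flow is a single graph of small slope. This graph contains the translate of $z$ by $2\pi$ in the $x$-direction, so $e_x$ is nearly tangent to it. By the description of the tangent plane in the proof of Lemma \ref{lem:signs}, $|n_v|$ is small along $\Gamma^a_t$ in this ball. Then $V^a(\pi,t)<0$, a contradiction. The claim follows, since $V^a$ is smallest at $x=0$.

By Lemma \ref{lem:linear}, the maximum principle and \eqref{eq:init}, we now have $|v+\delta'y|\le M+2$ on $L^a_t\cap\{y\ge0\}$ for $t\le t_1$. Also $|u|\le C\epsilon$. Let $r$ be a large constant, and let $t\ge r^2$. After rescaling by $r$, the part of $L^a_t$ in $\{y\ge0,\ r/2\le R\le4r\}$ lies within $C/r$ of the plane $\{\mu=0,\ v=-\delta'y,\ y\geq0,\ u=0\}$. By \eqref{eq:curv} it is smoothly close to this plane, with multiplicity one. So Lemma \ref{lem:area} applies on $[r^2,t_1]$ with $\vartheta=\frac12\arctan\delta'$. This bounds $t_1$, which was arbitrary.
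\end{proof}

\section{Proof of the main results}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
Parts (a), (b) and (c) were proved in Section \ref{sec:away}. The Lagrangian $F(\Lambda_{0,c})$ is exact because its first homology is generated by an orbit, and $\lambda(X)=2\mu=0$.

Let $(z^0,t_0)$ be a Harvey--Lawson point. By upper semicontinuity, nearby singular points have density less than $2$, so they are Harvey--Lawson points. For small $r$, the quotient of $L_{t_0}\cap\partial B_r(z^0)$ is a single loop, on which $w$ has winding number $\pm1$. The same is true at all times $t$ near $t_0$. If $L_t\cap B_r(z^0)$ missed the axis, this loop would bound a compact oriented surface on which $w\ne0$, which is impossible. So there are singular points in $B_r(z^0)$ at all nearby times.

Suppose that, at times $t_i\to t_0$, there were two distinct singular points, both converging to $z^0$. Rescale by the distance between them. Both have density $\pi/\sqrt3$, which is also the density at $(z^0,t_0)$. By (F1) the limit is self-similar about two different points, with density $\pi/\sqrt3$. By Lemma \ref{lem:selfsim} it is a Harvey--Lawson cone with two vertices, which is absurd. So there is exactly one singular point near $z^0$ at each nearby time. It depends continuously on $t$ because $S$ is closed.
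\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:life}]
Take a limit flow as in Section \ref{sec:sym}, and divide by the translation of $x$ by $2\pi$. The Lagrangian $L_0$ is exact in the quotient. Indeed, the primitive $\lambda-d(xu)$ is periodic, and it vanishes along the orbits and along the closed curve $\{y=0,\ z_1>0\}$ in $L_0$. Part (d) holds by construction.

By Proposition \ref{prop:flip} there is a point $(\pi,T_2)\in S$. By \eqref{eq:mono}, $(0,T_2)\notin U_+$. If $(0,T_2)$ were in $S$, then \eqref{eq:mono} would give $[0,\pi]\times\{T_2\}\subset S$, contrary to Proposition \ref{prop:types}(c). So $(0,T_2)\in U_-$. Since $(0,0)\in U_+$, there is a point $(0,T_1)\in S$ with $0<T_1<T_2$.

By \eqref{eq:mono}, the set $S$ meets each vertical line in an interval, and it meets each segment $[0,\pi]\times\{t\}$ in an interval. By Proposition \ref{prop:types}(c), the intervals on the lines $x=0$ and $x=\pi$ are single points, and the horizontal intervals are single points or empty. Thus $(0,t)\in U_+$ for $t<T_1$ and $(0,t)\in U_-$ for $t>T_1$, and likewise at $x=\pi$ with $T_2$ in place of $T_1$.

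It follows from \eqref{eq:mono} that there are no singular points for $t<T_1$ or $t>T_2$. At times $T_1$ and $T_2$ there is exactly one. For $T_1<t<T_2$ we have $(0,t)\in U_-$ and $(\pi,t)\in U_+$, so there is exactly one singular point $\xi(t)\in(0,\pi)$. The function $\xi$ is nondecreasing by \eqref{eq:mono}. Since $S$ is closed, $\xi$ is continuous, and it tends to $0$ and $\pi$ at the two ends of the interval.

The tangent flows are given by Proposition \ref{prop:types} and by the symmetry $\tau$, which exchanges $C_+$ and $C_-$. The estimate \eqref{eq:curv} is scale invariant and holds up to and including time $t$. So the dilations of the slice $L_t$ itself converge to $C_\pm$, smoothly away from the vertex.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nodal}]
If the theorem fails, it fails along a sequence of limit flows with $\epsilon\to0$ and $g'\to g$ in $C^3$. We suppress the index. The maps $F$ are $C\epsilon$-admissible and the initial data converge to $P$. By (F3) and (F2) the flows converge to the static flow $P$, smoothly away from the axis for $t>0$. The maximum principle gives $|u|+|\theta|\le C\epsilon$.

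\medskip
\noindent\emph{Step 1. The potential.} Let $a>0$. On $L^a_t$ the closed form $\lambda-2a\,d\arg z_1$ vanishes along the orbits, so it is exact. Hence $B^a=\beta+2t\theta-2a\arg z_1$ is single valued. We have $|\Box\log z_1|\le|z_1|^{-2}$ and $2|z_1|^2\ge R^2\ge2a$, so $|\Box B^a|\le3\sqrt a/R$. By \eqref{eq:evol}, $|B^a-b|+3\sqrt aR$ is a subsolution for every constant $b$. Apply (F1) and let $a\to0$. We obtain a caloric function $B$ on the regular part of the limit flow, with $dB=\lambda+2t\,d\theta$, such that
\begin{equation}\label{eq:rep}
|f(z,t)-b|\le\int_{L_0}|f-b|\,\rho_{z,t}\qquad\text{for all }b\in\R
\end{equation}
holds for $f=B$. The same inequality holds for $f=u$ and $f=\theta$.

On $\Lambda_{0,c}$ the form $\lambda$ has the primitive $c\sinh^{-1}(y/c)$, which is $o(\epsilon)(1+|z|)$ since $c\le\epsilon^2$. The Lie derivative of $\lambda$ along $JDg'$ is $d(z\cdot Dg'-2g')$. So we can normalize $B$ such that, at time zero, $|B|\le C\epsilon(1+|z|)$ and
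\[
\epsilon^{-1}(u,\ \theta,\ B)\longrightarrow\big(\partial_xg,\ \Delta g,\ z\cdot\nabla g-2g\big)\qquad\text{on }P_\pm\setminus\ell .
\]
By \eqref{eq:rep} these normalized functions stay locally bounded for $t>0$, grow at most linearly, and attain their initial values in the limit. By Lemma \ref{lem:conv} and uniqueness for the heat equation on $P_\pm$,
\[
\epsilon^{-1}(u,\ \theta,\ B)\longrightarrow\big(\partial_xG_\pm,\ \Delta G_\pm,\ z\cdot\nabla G_\pm-2G_\pm+2t\Delta G_\pm\big).
\]
Given a centre $(0,0,x_0)$ and a time $t_0$, put $B_0=B-x_0u-2t_0\theta$. This function is caloric, and at time $t_0$ it is a primitive of the Liouville form centred at $(0,0,x_0)$. The limit of $\epsilon^{-1}B_0$ takes the values $-2G_\pm$ at the centre.

Now let the centres vary along the sequence, converging to $(\bar x,\bar t)\in K$ on $\ell$. Suppose that $\mathcal D(\bar x,\bar t)>0$. Fix a small $r$, on which scale the limits above are nearly constant on each plane. By Lemma \ref{lem:conv}, for small $\epsilon$ the function $f=B_0$ satisfies
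\begin{equation}\label{eq:start}
\osc_{Q_r}f\le2\mathcal J(\varrho r),\qquad\mathcal J(\varrho r)\ge c_2\epsilon,
\end{equation}
for some fixed $c_2>0$. If $\mathcal D(\bar x,\bar t)<0$, then \eqref{eq:start} holds for $f=-B_0$. If $\partial_x\mathcal D(\bar x,\bar t)\neq0$, it holds for $f=u$ or for $f=-u$.

\medskip
\noindent\emph{Step 2. There are no two-plane points where $\partial_x\mathcal D\ne0$.} Suppose that the centres are two-plane points and that $\partial_x\mathcal D(\bar x,\bar t)\ne0$. By Proposition \ref{prop:two}, Lemma \ref{lem:jump} applies to $\pm u$ at all scales below $r$. With \eqref{eq:start} it gives $\mathcal J(\varrho^kr)\ge c_2\epsilon\varrho^{k/2}$ for all $k$. But $u$ is a coordinate function, so $\mathcal J(\varrho^kr)\le\varrho^kr$. For fixed $\epsilon$ and large $k$ this is a contradiction.

\medskip
\noindent\emph{Step 3. The neck where $\mathcal D\neq0$.} Let the centres be $\big((0,0,x_0),t_0\big)$, and suppose that $\mathcal D(\bar x,\bar t)>0$. Let $r_\epsilon$ be the infimum of those $r'$ for which the flow is $\kappa$-close to $P$ at all scales in $[r',r]$. Then $r_\epsilon\to0$.

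Let $s=\varrho^kr>r_\epsilon$. Lemma \ref{lem:jump} and \eqref{eq:start} give $\mathcal J(s)\ge c_2\epsilon(s/r)^{1/2}$ for $B_0$. To get an upper bound, integrate $d(B^a-x_0u-2t_0\theta)$ over the horizontal lift of the arc in Lemma \ref{lem:arc}. The Liouville form of $\C^2$ and the form $2a\,d\arg z_1$ both have norm at most $2R$. Since $x$ is constant on the arc, the $z_3$ part contributes $O(s^2)$. Letting $a\to0$, we get $\mathcal J(s)\le Cs^2$. Comparing the two bounds for the smallest such $s$ shows that $r_\epsilon\ge c_3\epsilon^{2/3}$.

Rescale by $r_\epsilon$. By (F3) the limit is a static invariant special Lagrangian in $\{\mu=0\}$, with entropy at most $2$. Since $|u|\le C\epsilon\ll r_\epsilon$, it lies in $\{u=0\}$. Its tangent planes therefore contain $X$ and $e_x$, and so $v$ is constant along them. Hence the limit is a sum of planes $P_\pm$ and cylinders $\Lambda_{0,c'}$. By the choice of $r_\epsilon$ it is close to $P$ but not equal to $P$. So it is $\Lambda_{0,c'}$ for a small $c'\neq0$, and the convergence is smooth. The primitive $c'\sinh^{-1}(y/|c'|)$ of $\lambda$ on $\Lambda_{0,c'}$ has a jump of the same sign as $c'$. Since $\mathcal J(s)>0$, we conclude that $c'>0$.

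As $|u|\ll r_\epsilon$ along the whole flow, there is no singular point with $(x,t)=(x_0,t_0)$. Moreover the slice $\Sigma_{t_0}\cap\{x=x_0,\ R\le r\}$ is a single arc. It runs along the lower sheet at the scales between $r$ and $r_\epsilon$, crosses the neck at $v>0$, and returns along the upper sheet. The change of $\arg w$ along it is therefore $\pi+o(1)$. If $\mathcal D(\bar x,\bar t)<0$, the same argument gives $c'<0$, and the change is $-\pi+o(1)$. This proves (a).

\medskip
\noindent\emph{Step 4. Existence of singular points.} In the setting of (b), suppose that at some time $t\in[t_1,t_2]$ there is no singular point with $x\in[x_1,x_2]$. Then $\Sigma_t\cap\{x_1\le x\le x_2,\ R\le r\}$ is a compact oriented surface on which $w\neq0$. Its boundary consists of the slices at $x_1$ and $x_2$, together with two arcs on $\{R=r\}$, along which $\arg w$ changes by $o(1)$. By Stokes' theorem, the changes of $\arg w$ along the two slices agree up to $o(1)$. By Step 3 they differ by $2\pi+o(1)$, a contradiction. So singular points exist at every such time, and by Step 2 they are all Harvey--Lawson points.
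\end{proof}

\begin{thebibliography}{99}

\bibitem{Behrndt} T. Behrndt, \emph{Mean curvature flow of Lagrangian submanifolds with isolated conical singularities}, arXiv:1107.4803.

\bibitem{CQZ} S.-C. Chang, H. Qiu and L. Zhang, \emph{Lawlor neck blow-ups for rational Lagrangian mean curvature flow in $\C^n$}, arXiv:2612.09478.

\bibitem{CY} B.-L. Chen and L. Yin, \emph{Uniqueness and pseudolocality theorems of the mean curvature flow}, Comm. Anal. Geom. 15 (2007).

\bibitem{HL} R. Harvey and H. B. Lawson, \emph{Calibrated geometries}, Acta Math. 148 (1982).

\bibitem{Haskins} M. Haskins, \emph{Special Lagrangian cones}, Amer. J. Math. 126 (2004).

\bibitem{Huisken} G. Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. 31 (1990).

\bibitem{JoyceU1} D. Joyce, \emph{$U(1)$-invariant special Lagrangian 3-folds I, II, III}, Adv. Math. 192 (2005).

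\bibitem{JoyceEMS} D. Joyce, \emph{Conjectures on Bridgeland stability for Fukaya categories of Calabi--Yau manifolds, special Lagrangians, and Lagrangian mean curvature flow}, EMS Surv. Math. Sci. 2 (2015).

\bibitem{LS} Y. Li and G. Sz\'ekelyhidi, \emph{Singularity formations in Lagrangian mean curvature flow}, arXiv:2410.22172.

\bibitem{LO} J. D. Lotay and G. Oliveira, \emph{Neck pinch singularities and Joyce conjectures in Lagrangian mean curvature flow with circle symmetry}, arXiv:2305.05744.

\bibitem{LSS} J. D. Lotay, F. Schulze and G. Sz\'ekelyhidi, \emph{Neck pinches along the Lagrangian mean curvature flow of surfaces}, arXiv:2208.11054.

\bibitem{Neves1} A. Neves, \emph{Singularities of Lagrangian mean curvature flow: zero-Maslov class case}, Invent. Math. 168 (2007).

\bibitem{Smoczyk} K. Smoczyk, \emph{A canonical way to deform a Lagrangian submanifold}, arXiv:dg-ga/9605005.

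\bibitem{StSu} M. Stolarski and W.-B. Su, \emph{Finite-time singularities of Lagrangian mean curvature flow with quantitatively precise dynamics}, arXiv:2607.03152.

\bibitem{Sz} G. Sz\'ekelyhidi, \emph{Generic neck pinch singularities along 2D Lagrangian mean curvature flow}, arXiv:2602.15771.

\bibitem{TY} R. P. Thomas and S.-T. Yau, \emph{Special Lagrangians, stable bundles and mean curvature flow}, Comm. Anal. Geom. 10 (2002).

\bibitem{White} B. White, \emph{A local regularity theorem for mean curvature flow}, Ann. of Math. 161 (2005).

\end{thebibliography}

\end{document}
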